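\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Dis}{\mathrm{Dis}}
\newcommand{\Capa}{\mathrm{Cap}_\alpha}
\newcommand{\hl}{\widehat{\ell}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Disconnection by Gaussian level sets]{Disconnection by Gaussian level sets:\\ minimal surfaces in all dimensions}
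\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a centered, stationary Gaussian field $f$ on $\Z^d$ or $\R^d$ whose covariance is asymptotic to $|x|^{-\alpha}$, with $0<\alpha\le d-1$. For levels $\ell$ above the local uniqueness threshold, we bound the probability that $\{f\le\ell\}$ fails to connect a large smooth domain to the complement of a larger one. The speed is $R^\alpha$ for $\alpha<d-1$, with the constant given by the least Riesz capacity of a separating surface. It is $R^{d-1}/\log R$ for $\alpha=d-1$, with the constant given by the least area of such a surface. The bound matches the lower bound whenever the phase transition is sharp. This establishes, in every dimension and for all smooth domains, the upper bound sought in \cite{CMN}, where for $\alpha=d-1\ge2$ even the order of decay was left open. Above the same threshold we also confirm the surface order decay conjectured in \cite{Sev} for $\alpha>d-1$.
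\end{abstract}

\section{Introduction}

The chance that a supercritical percolation model fails to connect a large set to a distant region has long been studied. For Bernoulli percolation it is exponentially small in the surface area, with a rate given by the Wulff construction (see \cite{Cerf} and the references therein). Long range correlations can make disconnection much cheaper. For the level sets of the Gaussian free field on $\Z^d$, $d\ge3$, its cost is proportional to the Newtonian capacity of the set (see \cite{Szn,NS,Nit}, together with \cite{DGRS}).

Throughout, $d\ge2$ and $f$ is a centered, stationary Gaussian field on $\T\in\{\Z^d,\R^d\}$, with continuous sample paths and covariance $K(x)=\E[f(0)f(x)]$. We mainly consider the case
\begin{equation}\label{eq:K}
\lim_{|x|\to\infty}|x|^\alpha K(x)=1\qquad\text{for some }\alpha\in(0,d-1]\,.
\end{equation}
A path is a continuous curve when $\T=\R^d$ and a nearest neighbor path when $\T=\Z^d$. A smooth domain is a non-empty compact $d$-dimensional smooth submanifold of $\R^d$ with boundary, not necessarily connected. For smooth domains $D^1\subset\inte D^2$, let
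$$
\Dis_R(D^1,D^2;\ell):=\big\{\text{no path in }\{f\le\ell\}\text{ joins }RD^1\text{ to the complement of }RD^2\big\}\,.
$$
The speed and the cost of this event are expressed through the following quantities.

\begin{defn}\label{def:cost}
For $\alpha>0$ set
$$
v_\alpha(R):=\begin{cases}R^\alpha,&\alpha<d-1,\\ R^{d-1}/\log R,&\alpha=d-1,\\ R^{d-1},&\alpha>d-1.\end{cases}
$$
Let $\omega$ be the volume of the unit ball of $\R^{d-1}$ and $\gamma:=(d-1)\omega$ the area of its boundary. For compact $S\subset\R^d$, let $1/\Capa(S)$ be the infimum of $\iint|x-y|^{-\alpha}\mu(dx)\mu(dy)$ over probability measures $\mu$ on $S$. The \emph{disconnection cost} is
$$
\cI_\alpha=\cI_\alpha(D^1,D^2):=\begin{cases}\inf_E\Capa(\partial E),&\alpha<d-1,\\ \gamma^{-1}\inf_E\cH^{d-1}(\partial E),&\alpha=d-1,\end{cases}
$$
with the infimum taken over smooth domains $E$ such that $D^1\subset\inte E$ and $E\subset\inte D^2$.
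\end{defn}

In the setting of \cite{CMN}, where $D^2$ has no holes, one may equally minimize over all compact sets separating $\partial D^1$ from $\partial D^2$ (see \cite[Proposition 1.1(5)]{CMN}). Writing $\ell_c$ for the percolation threshold of $\{f\le\ell\}$, Chiarini, Muirhead and Nitzschner conjectured in \cite[(1.8)]{CMN} that under \eqref{eq:K}, for all $\ell>\ell_c$,
\begin{equation}\label{eq:conj}
-\log\P\big(\Dis_R(D^1,D^2;\ell)\big)\sim\tfrac12(\ell-\ell_c)^2\,\cI_\alpha\,v_\alpha(R)\,.
\end{equation}
(For $\alpha=d-1$ the factor $\gamma$ is displayed there in both the cost and the speed. Theorem \ref{thm:main} shows that it should be counted once.)

As in \cite{Szn,Nit,CMN}, the bounds on the two sides of \eqref{eq:conj} involve two auxiliary thresholds. Let $\Lambda_r:=[-r,r]^d$ and, for an integer $b$, call a path \emph{long} if its diameter is at least $b/10$. Let $\mathrm{Ann}_\ell(b)$ be the event that a path in $\{f\le\ell\}\cap\Lambda_{2b}$ joins $\Lambda_b$ to $\partial\Lambda_{2b}$. For $\ell'<\ell$, let $\mathrm{LU}_{\ell',\ell}(b)$ be the event that $\{f\le\ell'\}\cap\Lambda_b$ contains a long path, and that each such path is joined within $\{f\le\ell\}\cap\Lambda_{2b}$ to each long path in $\{f\le\ell'\}\cap(\Lambda_b\pm be_i)$, $1\le i\le d$. Then
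\begin{align*}
\ell_\star&:=\sup\big\{a:\ \lim_{b\to\infty}\P(\mathrm{Ann}_a(b))=0\big\}\,,\\
\hl&:=\inf\big\{a:\ \lim_{b\to\infty}\P(\mathrm{LU}_{\ell',\ell}(b))=1\text{ for all }\ell>\ell'>a\big\}\,.
\end{align*}
These are the thresholds of \cite[(1.10)--(1.11)]{CMN}, except that we ask for no rate of convergence and, as in \cite{Szn}, impose local uniqueness at all pairs of levels above $a$. The phase transition is called \emph{sharp} when $\ell_\star=\hl$, the common value then being $\ell_c$.

For fields with a suitable convolution square root, \cite{CMN} proves the lower bound on the probability in \eqref{eq:conj}, with $\ell_\star$ in place of $\ell_c$. The upper bound, with $\hl$ in place of $\ell_c$, is proved there in three situations: when $\alpha\le d-2$; when $\alpha<d-1$ and $D^1$ is convex; and when $d=2$, provided that for $\alpha=1$ the set $D^1$ is connected and $D^2$ contains its convex hull. For $d\ge3$, $\alpha\in(d-2,d-1)$ and non-convex $D^1$, only the order $R^\alpha$ is obtained. For $d\ge3$ and $\alpha=d-1$ the order is not determined, even for a ball. Our main result covers all of these cases, and assumes nothing about $K$ beyond \eqref{eq:K}.

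\begin{thm}\label{thm:main}
Suppose that \eqref{eq:K} holds and $D^1\subset\inte D^2$ are smooth domains.
\begin{enumerate}[(a)]
\item For any $\ell>\hl$,
\begin{equation}\label{eq:ubd}
\limsup_{R\to\infty}\frac1{v_\alpha(R)}\log\P\big(\Dis_R(D^1,D^2;\ell)\big)\le-\frac12(\ell-\hl)^2\,\cI_\alpha\,.
\end{equation}
\item For any $\ell>\ell_\star$,
\begin{equation}\label{eq:lbd}
\liminf_{R\to\infty}\frac1{v_\alpha(R)}\log\P\big(\Dis_R(D^1,D^2;\ell)\big)\ge-\frac12(\ell-\ell_\star)^2\,\cI_\alpha\,.
\end{equation}
\end{enumerate}
\end{thm}

The proof of part (a) avoids any union bound over interfaces. By Gaussian isoperimetry, it suffices to bound below the Cameron--Martin norm of every shift $h$ that turns a typical sample into a disconnecting one. The argument then has three steps. First, we show that wherever an interface passes, the set on which $h$ is large carries a $(d-1)$-dimensional Frostman measure. Second, for $\alpha<d-1$, we pass to a scaling limit of $h$ and only afterwards choose the mesh at which the interface is viewed. This replaces the solidification estimates of \cite{NS} and the planar Beurling estimate of \cite{CMN}. Third, for $\alpha=d-1$, we spread the Frostman measures according to the flux of a vector field, which recovers the area of the interface with the right constant. Part (b) follows the change of measure argument of \cite{Szn} and \cite[Theorem 1.7]{CMN}. We include it since our assumptions are weaker.

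\begin{remark}
Several ingredients have precedents. Gaussian isoperimetry is used for sprinkled decoupling in \cite{Mui}. Isoperimetric inequalities for lattices perforated on many scales are developed in \cite{Sap}, and Lemma \ref{lem:geom}(a) rests on a simple inequality of this type. The emergence of area from logarithmically divergent energies is familiar from \cite{ABS}, and the related subcritical connection problem is treated in \cite{MS}.
\end{remark}

\begin{remark}
We do not prove that $\ell_\star=\hl$. For $d\ge3$, our result therefore gives \eqref{eq:conj} as stated only for fields whose phase transition is sharp, a proviso that is also present in the cases treated in \cite{CMN}. Corollary \ref{cor}(b) records what holds with no assumption on the thresholds.
\end{remark}

The first step of our proof applies to any rate of polynomial decay. Suppose only that
\begin{equation}\label{eq:Kbd}
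|K(x)|\le C_0(1+|x|)^{-\alpha}\qquad\text{for some }\alpha>0,\ C_0<\infty\,.
\end{equation}
With $B(x,r)$ denoting the closed Euclidean ball, let $\Dis_R(\infty;\ell)$ be the union over $m\ge2$ of the events $\Dis_R(B(0,1),B(0,m);\ell)$. Severo \cite{Sev} proved surface order decay of its probability, at all supercritical levels, for a class of smooth fields with $\alpha>d$, and conjectured that such decay extends to all $\alpha>d-1$ (see also \cite[Remarks 1.3(5)]{CMN}). We confirm this above $\hl$.

\begin{thm}\label{thm:surf}
Suppose that \eqref{eq:Kbd} holds.
\begin{enumerate}[(a)]
\item For any $\ell>\hl$ there exists $c>0$ such that for all large $R$,
$$
\P\big(\Dis_R(\infty;\ell)\big)\le e^{-c\,v_\alpha(R)}\,.
$$
\item Suppose further that $\alpha>d-1$, the negative part of $K$ is integrable over $\T$, and $\int_\T K\in(0,\infty]$. Then, for any $\ell>\hl$,
$$
-\log\P\big(\Dis_R(\infty;\ell)\big)=\Theta(R^{d-1})\,.
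$$
\end{enumerate}
\end{thm}

The two theorems have the following consequences.

\begin{cor}\label{cor}
\begin{enumerate}[(a)]
\item If \eqref{eq:K} holds and $\ell_\star=\hl$, then \eqref{eq:conj} holds for all smooth domains. In particular, for the planar Cauchy field, of covariance $(1+|x|^2)^{-1/2}$, and any $\ell>0$,
$$
-\log\P\big(\Dis_R(D^1,D^2;\ell)\big)\sim\frac{\ell^2}4\,\inf_E\{\cH^1(\partial E)\}\,\frac R{\log R}\,,
$$
with no restriction on the topology of $D^1$ or the size of $D^2$.
\item Under \eqref{eq:Kbd} we have $\ell_\star>-\infty$, and there is a finite $\ell_0$ such that Theorems \ref{thm:main} and \ref{thm:surf} remain valid with $\hl$ replaced by $\ell_0$. Thus, for every field satisfying \eqref{eq:K}, the left sides of \eqref{eq:ubd} and \eqref{eq:lbd} are both $-\frac12\cI_\alpha\ell^2+O(\ell)$ as $\ell\to\infty$.
\end{enumerate}
\end{cor}

For example, up to normalization, the restriction to $\Z^d$ of the Gaussian free field on $\Z^{d+1}$ satisfies \eqref{eq:K} with $\alpha=d-1$. The restriction of the free field on $\Z^{d+2}$ has non-summable covariance, yet falls under Theorem \ref{thm:surf}(b).

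We prove Theorem \ref{thm:main} in Section \ref{sec:main}. Its first step is reused in Section \ref{sec:surf} for Theorem \ref{thm:surf} and Corollary \ref{cor}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Preliminaries on Gaussian fields and capacities}

Let $H$ denote the Cameron--Martin space of $f$. For a compactly supported finite signed measure $\nu$ on $\T$, put $\cE(\nu):=\iint K(x-y)\nu(dx)\nu(dy)$. Then $K*\nu\in H$ and
\begin{equation}\label{eq:dual}
\|K*\nu\|_H^2=\cE(\nu)\,,\qquad\Big(\int h\,d\nu\Big)^2\le\|h\|_H^2\,\cE(\nu)\quad\forall h\in H\,.
\end{equation}
We view events as subsets of $C(\T)$. Where measurability is in doubt, upper bounds refer to outer probability and lower bounds to inner probability. Our upper bounds rely on the following form of the Borell--Sudakov--Tsirelson inequality (see \cite[Theorem 4.3.3]{Bog}).

\begin{thm}[Gaussian isoperimetry]\label{thm:iso}
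Suppose $\P(f\in A)\ge1/2$, and that $\|h\|_H\ge r$ whenever $g\in A$, $h\in H$ and $g+h\in F$. Then $\P(f\in F)\le e^{-r^2/2}$.
\end{thm}

For lower bounds we use the Cameron--Martin formula (see \cite[Section 2.4]{Bog}), combined with Chebyshev's inequality for the first assertion below and with Jensen's inequality for the second.

\begin{thm}[Cameron--Martin]\label{thm:cm}
Let $h\in H$. If $\P(f\in A)\ge1/2$, then
$$\P(f\in A+h)\ge\tfrac14\exp\big(-\tfrac12\|h\|_H^2-2\|h\|_H\big)\,.$$
If $A=-A$, then $\P(f\in A+h)\ge\exp(-\frac12\|h\|_H^2)\,\P(f\in A)$.
\end{thm}

We also need some classical potential theory (see \cite[Chapters I--II]{Lan}). For $0<\alpha<d$ the form $\langle\mu,\nu\rangle_\alpha:=\iint|x-y|^{-\alpha}\mu(dx)\nu(dy)$ is positive definite. The completion $\cX$ of $C_c^\infty(\R^d)$ in the associated norm $\|\cdot\|_\alpha$ is a separable Hilbert space. It contains each compactly supported signed measure whose variation has finite energy, and mollification does not increase the norm. The capacity $\Capa$ is continuous along decreasing sequences of compact sets. Each compact $S$ of positive capacity carries a measure $\mu\ge0$ with $\|\mu\|_\alpha^2=\Capa(S)$, whose potential $\int|x-y|^{-\alpha}\mu(dy)$ is at least one for Lebesgue almost every $x\in S$.

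We write $S^{+r}$ for the closed $r$-neighborhood of $S$, and $S^{-r}$ for the set of points at distance at least $r$ from the complement of $S$. For $x\in\R^d$, let $[x]:=x$ if $\T=\R^d$, and let $[x]$ be the vector of integer parts of $x$ if $\T=\Z^d$.

\subsection{Proof of Theorem \ref{thm:main}}

We start with the coarse graining. Fix $\delta>0$ and integers $b\ge1$, $n\ge2$. A family $(\cG_t)_{t\in[0,\delta]}$ of subsets of $C(\T)$ is \emph{stable} if, for $t+s\le\delta$,
$$
g\in\cG_t\ \text{ and }\ |h|\le s\text{ on }\Lambda_{2b}\qquad\Longrightarrow\qquad g+h\in\cG_{t+s}\,.
$$
Given such a family, a \emph{site} $z\in\Z^d$ is \emph{$t$-good} for $g$ if $g(bz+\cdot)\in\cG_t$. Set
$$
N_j:=n^j\,,\qquad M_0:=1\,,\qquad M_j:=N_1\cdots N_j\,,
$$
and call the sets $M_jz+\{0,\dots,M_j-1\}^d$, $z\in\Z^d$, the \emph{$j$-blocks}. For $j\ge1$, a $j$-block is $t$-good if at most $\sqrt{N_j}$ of its $(j-1)$-blocks are not $t$-good. We say \emph{good} for $\delta$-good, and \emph{bad} otherwise. Finally, put
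$$
k(R):=\lfloor(\log R)^{1/4}\rfloor\,,\qquad\text{so that}\quad M_{k(R)+1}=R^{o(1)}\,,
$$
and let $\Gamma_R$ be the set of $g$ for which all $k(R)$-blocks meeting $\Lambda_{R^2}$ are good.

The proof uses four lemmas, which we prove at the end of this section. The first shows that one estimate at one scale makes $\Gamma_R$ typical.

\begin{lem}\label{lem:sparse}
Suppose \eqref{eq:Kbd} holds and $n\ge n_0(d,\alpha,C_0,\delta)$. For any $b\ge1$ and any stable family with $\P(f\notin\cG_0)\le n^{-d}/2$, we have $\P(f\notin\Gamma_R)\le1/R$ for all large $R$.
\end{lem}

The second is deterministic. The density of $U$ in $Q$ is $|U\cap Q|/|Q|$, and a $*$-path is a sequence of sites with steps of $\ell^\infty$-length at most one.

\begin{lem}\label{lem:geom}
There is $C=C(d)$ such that the following hold for $n\ge n_1(d)$, any $k\ge1$ and any set of good sites.
\begin{enumerate}[(a)]
\item Let $Q\subset\Z^d$ be a cube of side $S\ge M_{k+1}$ which is a union of good $k$-blocks, and let $U\subset\Z^d$ have density in $[5^{-d},1-5^{-d}]$ in $Q$. Suppose $Z\subset\Z^d$ contains an endpoint of each edge that joins a good site in $U$ to a good site outside $U$. Then $Z\cap Q$ carries a probability measure $\nu$ with $\nu(B(x,r))\le C(r/S)^{d-1}$ for all $x\in\R^d$ and $r\ge1$.
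\item Each $*$-path of bad sites of $\ell^\infty$-diameter at least $M_k$ meets a bad $k$-block.
\end{enumerate}
\end{lem}

Next, call a family $(\nu_R)$ of signed measures on $\T$ \emph{tame} if for some finite $C$ the measure $\nu_R$ is supported in $B(0,CR)$ and $|\nu_R|(B(x,r))\le C(r/R)^{d-1}$ for all $x\in\R^d$, $r\ge1$. We write $\nu_R\Rightarrow\nu$ if the images of $\nu_R$ under $x\mapsto x/R$ converge weakly to $\nu$. For instance, given $\psi\in C_c^\infty(\R^d)$, the images $\psi_R$ of $\psi(x)dx$ under $x\mapsto[Rx]$ are tame and $\psi_R\Rightarrow\psi$.

\begin{lem}\label{lem:energy}
Suppose \eqref{eq:K} holds and $(\nu_R)$ is tame.
\begin{enumerate}[(a)]
\item If $\alpha<d-1$ and $\nu_R\Rightarrow\nu$, then $\nu\in\cX$ and $R^\alpha\cE(\nu_R)\to\|\nu\|_\alpha^2$.
\item If $\alpha=d-1$, $\nu_R\ge0$ and $r_0=R^{o(1)}\to\infty$, then uniformly in $x\in\T$,
$$
K*\nu_R(x)=(d-1)\int_{r_0}^{R/\log R}\nu_R(B(x,r))\frac{dr}{r^d}+o\Big(\frac{\log R}{R^{d-1}}\Big)\,.
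$$
\end{enumerate}
\end{lem}

The last lemma allows us to use rough competitors in Definition \ref{def:cost}.

\begin{lem}\label{lem:approx}
\begin{enumerate}[(a)]
\item Let $\alpha<d-1$. For each $\eps>0$ there is $r>0$ such that $\Capa(\partial W)\ge(1-\eps)\cI_\alpha$ for all compact $W$ with $(D^1)^{-r}\subset W\subset(D^2)^{+r}$.
\item If $\varphi:\R^d\to[0,1]$ equals one a.e.\ on $D^1$ and zero a.e.\ off $D^2$, then
$$
\sup\Big\{\int\varphi\dive\xi:\ \xi\in C_c^\infty(\R^d;\R^d),\ |\xi|\le1\Big\}\ge\gamma\,\cI_{d-1}\,.
$$
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We abbreviate $\Dis_R=\Dis_R(D^1,D^2;\ell)$ and $k=k(R)$. The constants $C$, and those implied by $\lesssim$, may depend on $f$, $D^1$, $D^2$, $\delta$, $n$ and $b$, but on nothing else unless we say so.

\smallskip\noindent
(a) {\bf Step I.} Fix $\delta>0$ such that $u:=\ell-\hl-5\delta>0$. For $t\in[0,\delta]$, let $\cG_t$ consist of those $g$ for which:
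\begin{enumerate}[(i)]
\item $\{g\le\hl+\delta+t\}\cap\Lambda_b$ contains a long path;
\item each long path in $\{g\le\hl+3\delta-t\}\cap\Lambda_b$ is joined within $\{g\le\hl+4\delta+t\}\cap\Lambda_{2b}$ to each long path in $\{g\le\hl+3\delta-t\}\cap(\Lambda_b\pm be_i)$, $1\le i\le d$.
\end{enumerate}
This family is stable, and $\cG_0$ contains $\mathrm{LU}_{\hl+\delta,\hl+4\delta}(b)\cap\mathrm{LU}_{\hl+3\delta,\hl+4\delta}(b)$. We fix $n\ge\max(n_0,n_1)$, and then $b$ so large that Lemma \ref{lem:sparse} applies. In view of Theorem \ref{thm:iso} it suffices to prove the following claim, after which \eqref{eq:ubd} follows on taking $\delta\downarrow0$.

\smallskip\noindent
\emph{Claim. Suppose that along a sequence $R\to\infty$ there are $g=g_R\in\Gamma_R$ and $h=h_R\in H$ with $g+uh\in\Dis_R$ and $\|h\|_H^2\le\kappa\,v_\alpha(R)$. Then $\kappa\ge\cI_\alpha$.}

\smallskip
Let $Z$ be the set of sites $z$ for which $h(x_z)\ge1$ at some point $x_z\in\T\cap(bz+\Lambda_{2b})$. Call a site \emph{open} if it is good for $g$ and not in $Z$. At $t=\delta$, the level in (i) coincides with the lower level in (ii). Hence a nearest neighbor path $z_0,\dots,z_m$ of open sites yields a path from $bz_0+\Lambda_b$ to $bz_m+\Lambda_b$ on which $g\le\hl+5\delta$ and $h<1$, so that $g+uh\le\ell$.

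Let $I:=\{z:bz+\Lambda_b\subset RD^1\}$, and let $U$ consist of $I$ and of all sites on open nearest neighbor paths starting in $I$. Since $g+uh\in\Dis_R$, the box $bz+\Lambda_b$ meets $RD^2$ for every $z\in U$. By construction, no edge joins an open site in $U$ to an open site outside $U$, so $Z$ satisfies the hypothesis of Lemma \ref{lem:geom}(a). Moving the mass at each $z$ to $x_z$, we deduce that any cube $Q$ as in that lemma gives a probability measure $\nu$ on $\T$ with
\begin{equation}\label{eq:frost}
\operatorname{supp}\nu\subset\{h\ge1\}\cap(bQ+\Lambda_{2b})\,,\qquad\nu(B(x,r))\lesssim(r/S)^{d-1}\quad\forall x,\ \forall r\ge1\,.
\end{equation}

Now let $s\ge M_{k+1}$ be a multiple of $M_k$, with $L:=bs\le R$. Let $V$ be the set of $y\in\Z^d$ for which $U$ has density at least $1/2$ in $sy+\{0,\dots,s-1\}^d$. Then
\begin{equation}\label{eq:W}
W:=\frac LR\big(V+[0,1]^d\big)\qquad\text{satisfies}\qquad(D^1)^{-CL/R}\subset W\subset(D^2)^{+CL/R}\,.
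\end{equation}
Let $\partial V$ be the set of $y\in V$ at $\ell^\infty$-distance one from some $y'\notin V$, so the cubes $\frac LR(y+[0,1]^d)$, $y\in\partial V$, cover $\partial W$. For such $y$ and $y'$, the two corresponding cubes of sites lie in a cube $Q$ of side $2s$ made of $k$-blocks. These blocks are good because $g\in\Gamma_R$, and $U$ has density in $[2^{-d-1},1-2^{-d-1}]$ in $Q$. By \eqref{eq:frost}, each $y\in\partial V$ thus has a probability measure $\nu_y$ with
\begin{equation}\label{eq:nuy}
\operatorname{supp}\nu_y\subset\{h\ge1\}\cap B(Ly,CL)\,,\qquad\nu_y(B(x,r))\lesssim(r/L)^{d-1}\quad\forall x,\ \forall r\ge1\,.
\end{equation}

\smallskip\noindent
{\bf Step II.} Here we prove the claim for $\alpha<d-1$. By \eqref{eq:dual} and Lemma \ref{lem:energy}(a), for each tame $\nu_R\Rightarrow\nu$,
\begin{equation}\label{eq:bdd}
\limsup_{R\to\infty}\Big|\int h_R\,d\nu_R\Big|\le\sqrt\kappa\,\|\nu\|_\alpha\,.
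\end{equation}
Take a countable subset of $C_c^\infty(\R^d)$ that is dense in $\cX$ and is a vector space over $\mathbb{Q}$. Pass to a subsequence along which $\int h_R\,d\psi_R$ converges for each $\psi$ in this set. By \eqref{eq:bdd}, the limit equals $\langle\sigma,\psi\rangle_\alpha$ for some $\sigma\in\cX$ with $\|\sigma\|_\alpha\le\sqrt\kappa$. Applying \eqref{eq:bdd} to $\nu_R-\psi_R$ and letting $\psi\to\nu$, we find that along this subsequence, or any further one,
\begin{equation}\label{eq:sigma}
\int h_R\,d\nu_R\to\langle\sigma,\nu\rangle_\alpha\qquad\text{for all tame }\nu_R\Rightarrow\nu\,.
\end{equation}

Fix $\eps>0$ and $\psi\in C_c^\infty(\R^d)$ with $\|\sigma-\psi\|_\alpha\le\eps$. The potential $x\mapsto\int|x-y|^{-\alpha}\psi(y)dy$ is Lipschitz, with some constant $A_\psi$. Next fix $\rho\in(0,1)$ and choose $s$ in Step I so that $L/R\to\rho$. By \eqref{eq:W}, the set $V$ takes finitely many values. Along a further subsequence we may therefore assume that $V$ is constant and that the tame families $\nu_y$ satisfy $\nu_y\Rightarrow\bar\nu_y$ for all $y\in\partial V$. From \eqref{eq:nuy} and \eqref{eq:sigma}, the probability measure $\bar\nu_y$ is supported in $B(\rho y,C\rho)$ and
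$$
\langle\sigma,\bar\nu_y\rangle_\alpha\ge1\,,\qquad\bar\nu_y(B(x,r))\lesssim(r/\rho)^{d-1}\quad\forall x,\ \forall r>0\,.
$$
As $\alpha<d-1$, the last bound gives $\int|x-x'|^{-\alpha}\bar\nu_y(dx')\lesssim\rho^{-\alpha}$ for all $x$. Together with the location of the supports, this implies that
\begin{equation}\label{eq:mutual}
\langle\bar\nu_y,\bar\nu_{y'}\rangle_\alpha\lesssim\rho^{-\alpha}(1+|y-y'|)^{-\alpha}\,,\qquad y,y'\in\partial V\,.
\end{equation}

Put $W_\rho:=\rho(V+[0,1]^d)$ and partition $\partial W_\rho$ into Borel sets $F_y\subset\rho(y+[0,1]^d)$, $y\in\partial V$. Given a probability measure $\mu$ of finite energy on $\partial W_\rho$, let
$$
\widetilde\mu:=\sum_{y\in\partial V}\mu(F_y)\,\bar\nu_y\,.
$$
Since $|x-x'|\lesssim\rho(1+|y-y'|)$ for $x\in F_y$ and $x'\in F_{y'}$, we get from \eqref{eq:mutual} that $\|\widetilde\mu\|_\alpha\lesssim\|\mu\|_\alpha$. Moreover, $\widetilde\mu$ is obtained from $\mu$ by moving mass a distance of at most $C\rho$. Consequently,
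\begin{align*}
1\le\langle\sigma,\widetilde\mu\rangle_\alpha\le\langle\psi,\widetilde\mu\rangle_\alpha+\eps\|\widetilde\mu\|_\alpha
&\le\langle\psi,\mu\rangle_\alpha+CA_\psi\rho+C\eps\|\mu\|_\alpha\\
&\le(\sqrt\kappa+C\eps)\|\mu\|_\alpha+CA_\psi\rho\,.
\end{align*}
Minimizing over $\mu$ gives
$$
(1-CA_\psi\rho)\,\Capa(\partial W_\rho)^{1/2}\le\sqrt\kappa+C\eps\,.
$$
Note that $\psi$ was chosen before $\rho$, and that $(D^1)^{-C\rho}\subset W_\rho\subset(D^2)^{+C\rho}$ by \eqref{eq:W}. Taking $\rho\downarrow0$ with the help of Lemma \ref{lem:approx}(a), and then $\eps\downarrow0$, we conclude that $\cI_\alpha\le\kappa$.

\smallskip\noindent
{\bf Step III.} For $\alpha=d-1$ we take $s=M_{k+1}$, so $L=R^{o(1)}$. Along a subsequence, the indicators of the sets $W=W_R$ converge weakly in $L^2$ to some $\varphi$, which by \eqref{eq:W} satisfies the hypotheses of Lemma \ref{lem:approx}(b). It thus suffices to show that for each smooth, compactly supported vector field $\xi$ with $|\xi|\le1$,
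\begin{equation}\label{eq:flux-goal}
\limsup_{R\to\infty}\int_{W_R}\dive\xi\le\gamma\kappa\,.
\end{equation}
In this step constants may also depend on $\xi$. Let $\Phi_\tau$ be the flow of $\xi$, fix $t\in(0,1)$, and set $X:=\{x\in W:\Phi_t(x)\notin W\}$. The Jacobian of $\Phi_{-t}$ is $1-t\dive\xi+O(t^2)$, hence
\begin{equation}\label{eq:mass}
m:=\frac{|X|}t\ge\frac{|W|-|\Phi_{-t}(W)|}t\ge\int_W\dive\xi-Ct\,.
\end{equation}

We next bound the volume of the set $O$ of points $x$ whose trajectory $\{\Phi_\tau(x):0\le\tau\le t\}$ meets a given ball $B=B(x_0,r)$. Let $\mathbf n$ be the outer normal of $B$. Each point of $O\setminus B$ is of the form $\Phi_{-\tau}(x')$, with $\tau\in(0,t]$, $x'\in\partial B$ and $\xi(x')\cdot\mathbf n(x')\le0$. The map $(\tau,x')\mapsto\Phi_{-\tau}(x')$ has Jacobian at most $e^{Ct}|\xi(x')\cdot\mathbf n(x')|$. Further,
$$
\int_{\partial B}(\xi\cdot\mathbf n)^-\le\int_{\partial B}(\xi(x_0)\cdot\mathbf n)^-+Cr^d\le\omega r^{d-1}+Cr^d\,.
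$$
By the area formula,
\begin{equation}\label{eq:tube}
t^{-1}|O|\le e^{Ct}\,\omega\,r^{d-1}\,(1+Cr/t)\,.
\end{equation}

The trajectory of each $x\in X$ meets $\partial W$. Let $y(x)$ be the lexicographically first $y\in\partial V$ whose cube $\frac LR(y+[0,1]^d)$ it meets, and define
$$
\nu_R:=\frac1t\int_X\nu_{y(x)}\,dx\,.
$$
This measure has mass $m$ and is supported in $\{h\ge1\}$. If $\nu_{y(x)}$ charges $B(x',r)$, then the trajectory of $x$ meets $B(x'/R,(r+CL)/R)$. So by \eqref{eq:tube},
\begin{equation}\label{eq:sharp}
\nu_R(B(x',r))\le e^{Ct}\omega\Big(\frac{r+CL}R\Big)^{d-1}\Big(1+\frac{C(r+CL)}{tR}\Big)\,.
\end{equation}
For $1\le r\le L$, by \eqref{eq:nuy} we may multiply the right side of \eqref{eq:sharp} by $C(r/L)^{d-1}$. Since also $m\le|W|/t$, it follows that $(\nu_R)$ is tame, with a constant depending on $t$.

Uniformly over $L\log R\le r\le R/\log R$, the right side of \eqref{eq:sharp} is $(e^{Ct}\omega+o(1))(r/R)^{d-1}$. Lemma \ref{lem:energy}(b) with $r_0=L\log R$ therefore gives
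$$
\cE(\nu_R)\le m\sup_xK*\nu_R(x)\le m\,\frac{e^{Ct}\gamma+o(1)}{v_{d-1}(R)}\,.
$$
On the other hand, by \eqref{eq:dual},
$$
m^2\le\Big(\int h\,d\nu_R\Big)^2\le\kappa\,v_{d-1}(R)\,\cE(\nu_R)\,.
$$
Hence $m\le\kappa e^{Ct}\gamma+o(1)$. Combining this with \eqref{eq:mass} and taking $t\downarrow0$ yields \eqref{eq:flux-goal}, which completes the proof of part (a).

\medskip\noindent
(b) Fix $a<a+\delta<\ell_\star$. Now let $\cG_t$ consist of those $g$ for which no path in $\{g\le a+\delta-t\}\cap\Lambda_{2b}$ joins $\Lambda_b$ to $\partial\Lambda_{2b}$. This family is stable, and we again fix $n$ and then $b$ so that Lemmas \ref{lem:sparse} and \ref{lem:geom} apply. Set $w:=bM_{k+1}=R^{o(1)}$. If a path in $\{g\le a\}$ has diameter at least $w$, then $z$ is bad whenever the path visits $bz+\Lambda_b$. These sites contain a $*$-path of $\ell^\infty$-diameter at least $M_k$. So by Lemma \ref{lem:geom}(b), for any fixed $C$ and all large $R$,
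\begin{equation}\label{eq:nopath}
g\in\Gamma_R\quad\Longrightarrow\quad\{g\le a\}\cap B(0,CR)\text{ contains no path of diameter at least }w\,.
\end{equation}

Let $S=\partial E$ for a domain $E$ as in Definition \ref{def:cost}. Each path from $RD^1$ to the complement of $RD^2$ has a sub-path of diameter at least $w$ within $(RS)^{+2w}$. Thus, if $h\ge1$ on $\T\cap(RS)^{+2w}$, then $\Gamma_R+(\ell-a)h\subset\Dis_R$. By Theorem \ref{thm:cm}, it remains to find for each $\eps>0$ such functions $h\in H$, for which $\|h\|_H^2/v_\alpha(R)$ tends to at most $(1+\eps)^3$ times the cost of $S$. We then get \eqref{eq:lbd} on taking $\eps\downarrow0$, $a\uparrow\ell_\star$, and optimizing over $E$.

For $\alpha<d-1$, choose $r>0$ with $\Capa(S^{+2r})\le(1+\eps)\Capa(S)$. Mollifying the equilibrium measure of $S^{+2r}$ at scale $r$ gives $\psi\in C_c^\infty(\R^d)$ with $\|\psi\|_\alpha^2\le(1+\eps)\Capa(S)$, whose potential is at least one on $S^{+r}$. By \eqref{eq:K}, the difference between $R^\alpha K*\psi_R(x)$ and the value of this potential at $x/R$ tends to zero, uniformly over $x\in\T\cap RS^{+r}$. In view of \eqref{eq:dual} and Lemma \ref{lem:energy}(a), we may take $h=(1+\eps)R^\alpha K*\psi_R$.

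For $\alpha=d-1$, let $\nu_R$ be the image of the surface measure of $S$ under $x\mapsto[Rx]$. This family is tame. As $S$ is smooth, $\nu_R(B(x,r))=(\omega+o(1))(r/R)^{d-1}$ uniformly over $x\in(RS)^{+2w}$ and $w\log R\le r\le R/\log R$. By Lemma \ref{lem:energy}(b), we have $K*\nu_R=(\gamma+o(1))/v_{d-1}(R)$ uniformly on $\T\cap(RS)^{+2w}$, a set which contains the support of $\nu_R$. So $h=(1+\eps)\gamma^{-1}v_{d-1}(R)K*\nu_R$ is eventually at least one there, and
$$
\|h\|_H^2=\big((1+\eps)^2\gamma^{-1}\cH^{d-1}(S)+o(1)\big)v_{d-1}(R)\,,
$$
as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
Put $\theta:=\min(\alpha,1)/d$ and $t_j:=\delta(1-2^{-j})$, and let $p_j$ be the probability that a given $j$-block is not $t_j$-good for $f$. Call the union of the boxes $bz+\Lambda_{2b}$, over the sites $z$ of a block, the \emph{region} of that block. By induction on $j$, a $j$-block that is $t$-good for $g$ is $(t+s)$-good for $g+h$ whenever $|h|\le s$ on its region. In particular, $t_j$-good blocks are good.

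We show that for $j\ge1$,
\begin{equation}\label{eq:induct}
N_j^d\,p_{j-1}\le\tfrac12\qquad\Longrightarrow\qquad p_j\le\exp(-n^{\theta j/4})\,.
\end{equation}
Fix a $j$-block, and let $A$ be the event that all of its $(j-1)$-blocks are $t_{j-1}$-good. By assumption, $\P(f\in A)\ge1/2$. Suppose that $g\in A$, $h\in H$, and the $j$-block is not $t_j$-good for $g+h$. Then there are $m>n^{j/2}$ distinct $(j-1)$-blocks, with points $x_1,\dots,x_m$ in their respective regions, such that $|h(x_i)|>\delta2^{-j}$. A unit cube meets at most $C(d)$ of these regions, so by \eqref{eq:Kbd},
$$
\sum_{i,i'}|K(x_i-x_{i'})|\le Cm^{2-\theta}\,,
$$
with $C=C(d,\alpha,C_0)$. Applying \eqref{eq:dual} with $\nu=\sum_i\operatorname{sgn}(h(x_i))\delta_{x_i}$ gives
$$
\|h\|_H^2\ge C^{-1}\delta^24^{-j}n^{\theta j/2}\ge2n^{\theta j/4}\,,
$$
once $n_0$ is large enough. Now \eqref{eq:induct} follows from Theorem \ref{thm:iso}.

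The hypothesis of \eqref{eq:induct} holds for $j=1$ by assumption. It propagates, since for large $n_0$ we have $n^{d(j+1)}\exp(-n^{\theta j/4})\le1/2$ for all $j\ge1$. Finally, $n^{\theta k(R)/4}/\log R\to\infty$, so a union bound over the $O(R^{2d})$ blocks completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:geom}]
Here all constants depend only on $d$.

\noindent(a). For $U\subset\Z^d$, let $e(U)$ be the number of edges of $Q$ that join a good site in $U$ to a good site outside $U$. We first show that
\begin{equation}\label{eq:isop}
U\text{ has density in }[6^{-d},1-6^{-d}]\text{ in }Q\qquad\Longrightarrow\qquad e(U)\ge cS^{d-1}\,.
\end{equation}
We use the elementary isoperimetric inequality for boxes: if a discrete box with sides in $\{N,2N\}$ is split into two parts, each of at least $\eta N^d$ points, then at least $c\eta N^{d-1}$ edges join the two parts.

We may assume that $e(U)\le S^{d-1}$. Starting from $U_0:=U\cap Q$, we construct sets $U_j\subset Q$, $j\le k$, each a union of $j$-blocks. Let $E_j$ be the number of pairs of adjacent good $j$-blocks in $Q$ of which exactly one is in $U_j$, and set $e_j:=M_j^{d-1}E_j$. The sets will satisfy
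\begin{equation}\label{eq:step}
e_j\le(1+CN_j^{-1/4})\,e_{j-1}\,,\qquad|U_j\triangle U_{j-1}|\le CN_j^{-1/4}S^d\,.
\end{equation}
For large $n$ the first bound keeps $e_j\le2e_0\le2S^{d-1}$ throughout. The second keeps the density of $U_k$ in $[7^{-d},1-7^{-d}]$. All $k$-blocks of $Q$ are good, so $e_k\ge cS^{d-1}$ by the isoperimetric inequality for boxes, and \eqref{eq:isop} follows.

To construct $U_j$, write $N=N_j$, $\eta=N^{-1/4}$ and $E=E_{j-1}$. We regard the $(j-1)$-blocks as points of a lattice, and call the $E$ pairs counted at level $j-1$ \emph{cut edges}. For a $j$-block $A$, let $\phi(A)$ be the density of $U_{j-1}$ in $A$.

Consider adjacent good $j$-blocks $A$ and $A'=A+Ne_i$. If the endpoints of the lattice segment from $x\in A$ to $x+Ne_i$ lie on different sides of $U_{j-1}$, then this segment contains a cut edge or a bad point. There are at most $2\sqrt N$ bad points in $A\cup A'$, each on at most $N$ such segments. Hence
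\begin{equation}\label{eq:diff}
|\phi(A)-\phi(A')|\le T(A,A')+2N^{-1/2}\,,
\end{equation}
where $N^dT(A,A')$ is the number of these segments that contain a cut edge. Each edge lies on at most $N$ segments in total, so the sum of $T(A,A')$ over all pairs is at most $N^{1-d}E$.

Call the pair \emph{mixed} if the larger of $\phi(A),\phi(A')$ exceeds $\eta$ and the smaller is below $1-\eta$. For large $n$, the box $A\cup A'$ of a mixed pair contains at least
$$
c\eta N^{d-1}-4d\sqrt N\ge c'N^{d-5/4}
$$
cut edges. So there are at most $CN^{5/4-d}E$ mixed pairs. The same argument gives the same bound on the number of good $j$-blocks with $\phi\in(\eta,1-\eta)$.

Only mixed pairs can be separated by a threshold $\lambda\in(\eta,1-\eta)$. So by \eqref{eq:diff}, the integral over such $\lambda$ of the number of good adjacent pairs that are separated by $\lambda$ is at most
$$
N^{1-d}E+2N^{-1/2}\cdot CN^{5/4-d}E=(1+2CN^{-1/4})N^{1-d}E\,.
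$$
For some such $\lambda$, the union $U_j$ of the $j$-blocks with $\phi>\lambda$ therefore satisfies the first bound in \eqref{eq:step}.

Turning to the second bound, the good $j$-blocks with $\phi\notin(\eta,1-\eta)$ contribute at most $\eta S^d$ to $|U_j\triangle U_{j-1}|$. Since $S\ge M_{j+1}$, the other good $j$-blocks have total volume at most
$$
CN^{5/4-d}E\,M_j^d=CN^{1/4}M_j\,e_{j-1}\le CN^{-3/4}S^d\,.
$$
Finally, the fraction $\beta_j$ of $Q$ covered by bad $j$-blocks satisfies $\beta_k=0$ and $\beta_j\le\beta_{j+1}+N_{j+1}^{1/2-d}$, hence $\beta_j\le2/N$. This proves \eqref{eq:step}, and with it \eqref{eq:isop}.

Now take $U$ and $Z$ as in the statement. Suppose that $Z\cap Q$ is covered by lattice cubes $Q_i$ of sides $r_i$, with $\sum_ir_i^{d-1}\le c_1S^{d-1}$ and $c_1<1$. Then $r_i\le S$, so the cubes have total volume at most $c_1S^d$. For small $c_1$, we can thus apply \eqref{eq:isop} to $U':=U\cup\bigcup_iQ_i$. An edge counted by $e(U')$ must leave one of the cubes $Q_i$, for otherwise it would join a good site of $U$ to a good site outside $U$ and have no endpoint in $Z$. Hence $cS^{d-1}\le2d\sum_ir_i^{d-1}$, which is impossible if $c_1$ is small enough.

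For such $c_1$, every cover of $Z\cap Q$ by dyadic cubes has $\sum_ir_i^{d-1}>c_1S^{d-1}$. We now argue as in Frostman's lemma, applying the max-flow min-cut theorem to the finite tree of dyadic cubes anchored at a corner of $Q$. This gives a measure on $Z\cap Q$ of mass at least $c_1S^{d-1}$, which assigns at most $r^{d-1}$ to each dyadic cube of side $r\ge1$. Normalizing it produces $\nu$.

\smallskip\noindent
(b). We use induction on $k$, the case $k=0$ being trivial. Passing to a sub-path, we may assume that the diameter is exactly $M_k$, so the path meets at most $2^d$ of the $k$-blocks. In some coordinate direction it crosses $\lfloor N_k/3\rfloor$ parallel slabs of width $M_{k-1}$, at mutual distances of at least $2M_{k-1}$. By the induction hypothesis, each crossing meets a bad $(k-1)$-block, and these blocks are distinct. For large $n$ we have $2^{-d}\lfloor N_k/3\rfloor>\sqrt{N_k}$, so one of the $k$-blocks met by the path is bad.
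\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
Note that \eqref{eq:K} implies \eqref{eq:Kbd}. By tameness, for each $x$ and $r\ge1$,
\begin{equation}\label{eq:shell}
\int_{B(x,1)}|K(x-y)|\,|\nu_R|(dy)\lesssim R^{1-d}\,,\qquad\int_{r<|x-y|\le2r}|K(x-y)|\,|\nu_R|(dy)\lesssim R^{1-d}r^{d-1-\alpha}\,,
\end{equation}
where the constants now also depend on the tameness constant.

\noindent(a). By \eqref{eq:shell}, pairs of points at distance at most $\eps R$ contribute $O(\eps^{d-1-\alpha})$ to $R^\alpha\cE(\nu_R)$. The limit satisfies $|\nu|(B(x,r))\lesssim r^{d-1}$ for all $r>0$. Hence $\nu\in\cX$, and pairs at distance at most $\eps$ contribute $O(\eps^{d-1-\alpha})$ to $\|\nu\|_\alpha^2$. Away from the diagonal, $R^\alpha K(x-y)$ is uniformly close to $|x/R-y/R|^{-\alpha}$. The assertion follows by using a continuous cut-off near the diagonal and taking $\eps\downarrow0$.

\noindent(b). By \eqref{eq:shell} and the boundedness of the total mass, the distances below $r_0$ and above $R/\log R$ contribute $O(R^{1-d}(\log r_0+\log\log R))$ to $K*\nu_R(x)$. In the remaining range $K(x-y)=(1+o(1))|x-y|^{1-d}$. Integrating by parts gives the stated main term, which is $O(R^{1-d}\log R)$, and boundary terms that are $O(R^{1-d})$.
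\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Let $\Psi_\tau$ be the flow of a smooth, compactly supported vector field that equals the outer normal on $\partial D^1$ and the inner normal on $\partial D^2$. For small $\tau>0$, the map $\Psi_\tau$ is bi-Lipschitz with constant $1+O(\tau)$. By compactness, there is $r=r(\tau)>0$ such that $\Psi_\tau((D^1)^{-r})$ is a neighborhood of $D^1$ and $\Psi_\tau((D^2)^{+r})\subset\inte D^2$.

\noindent(a). Let $W':=\Psi_\tau(W)$, so $\Capa(\partial W')\le(1+O(\tau))\Capa(\partial W)$. Mollify the indicator of $W'$ at a small scale $r'$, and let $E$ be the super-level set of the result at a regular value in $(0,1)$. Then $E$ is admissible in Definition \ref{def:cost} and $\partial E\subset(\partial W')^{+r'}$. Taking $r'\downarrow0$ gives $\cI_\alpha\le\Capa(\partial W')$, and it remains to choose $\tau$ small.

\noindent(b). The supremum is the total variation of $\varphi$, which we may assume to be finite. Composition with $\Psi_\tau^{-1}$ multiplies it by at most $1+O(\tau)$, and mollification does not increase it. We thereby get a smooth function that equals one near $D^1$ and has compact support in $\inte D^2$. By Sard's theorem, for almost every value in $(0,1)$ its super-level set is admissible in Definition \ref{def:cost}. By the co-area formula its total variation is thus at least $\gamma\cI_{d-1}$, and we conclude by taking $\tau\downarrow0$.
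\end{proof}

\section{Proof of Theorem \ref{thm:surf}}\label{sec:surf}

Step I of the preceding proof used only \eqref{eq:Kbd}. We now apply it at the scale where the set $U$ stops filling the cubes centered at the origin.

\begin{proof}[Proof of Theorem \ref{thm:surf}]
(a). Fix $\delta$, $u$, $(\cG_t)$, $n$ and $b$ as in Step I. With $R_j:=2^jR$, by Lemma \ref{lem:sparse} the event $\Gamma:=\bigcap_{j\ge0}\Gamma_{R_j}$ has probability at least $1/2$ for all large $R$. Suppose $g\in\Gamma$, $h\in H$ and $g+uh\in\Dis_R(\infty;\ell)$. Define $Z$, $I$ and $U$ as in Step I, with $D^1=B(0,1)$ and $D^2$ a ball for which disconnection occurs. In particular, $U$ is finite.

Let $s_j$ be the largest multiple of $M_{k(R_j)}$ not exceeding $R_j/(2b\sqrt d)$, and let $Q_j:=\Z^d\cap[-s_j,s_j)^d$. For large $R$ we have $Q_0\subset I$ and $s_j\le s_{j+1}\le3s_j$. Further, each $Q_j$ is a union of good $k(R_j)$-blocks, of side at least $M_{k(R_j)+1}$. Let $j\ge1$ be the first index for which $U$ has density less than $1/2$ in $Q_j$. This density is at least $3^{-d}/2\ge5^{-d}$, so \eqref{eq:frost} provides a probability measure $\nu$ on $\{h\ge1\}\cap B(0,CR_j)$ with $\nu(B(x,r))\lesssim(r/R_j)^{d-1}$ for all $r\ge1$. Summing over dyadic shells, we find from \eqref{eq:Kbd} that
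$$
\cE(\nu)\lesssim R_j^{1-d}\sum_{i\ge0:\,2^i\le CR_j}2^{i(d-1-\alpha)}\lesssim\frac1{v_\alpha(R_j)}\le\frac1{v_\alpha(R)}\,.
$$
Hence $v_\alpha(R)\lesssim\|h\|_H^2$ by \eqref{eq:dual}, and Theorem \ref{thm:iso} gives the stated bound.

\smallskip\noindent
(b). In view of part (a), only a lower bound on the probability is needed. Integrals over $\Z^d$ refer to the counting measure. Choose $r_1$ such that
$$
c_0:=\int_{\T\cap B(0,r_1)}K^+-\int_\T K^->0\,.
$$
Let $S:=\T\cap\partial\Lambda_{\lceil R\rceil+1}$ and $F:=\T\cap S^{+r_1}$, and set $h:=\int_FK(\cdot-y)dy$, so that $h\ge c_0$ on $S$. The part of $F$ in any ball of radius $r\ge1$ has measure $O(r^{d-1})$. As $\alpha>d-1$, it follows that
$$
\|h\|_H^2\le|F|\sup_x\int_F|K(x-y)|dy\lesssim R^{d-1}\,.
$$
Choose $M$ with $\P(\sup_{\Lambda_1}|f|\le M)\ge1/2$, and let $A:=\{g:\sup_S|g|\le M\}$. We cover $S$ by $O(R^{d-1})$ translates of $\Lambda_1$. The Gaussian correlation inequality \cite{Roy} states that symmetric convex events are positively correlated, hence $\P(f\in A)\ge e^{-CR^{d-1}}$.

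With $\lambda:=(M+|\ell|+1)/c_0$, each element of $A+\lambda h$ exceeds $\ell$ on $S$, and so belongs to $\Dis_R(\infty;\ell)$. The second assertion of Theorem \ref{thm:cm} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a). The first assertion is immediate from Theorem \ref{thm:main}. For the planar Cauchy field $\gamma=2$, while $\ell_\star=\hl=0$ by \cite{MRV,MS} and planar duality (see \cite[below (1.12)]{CMN}).

\noindent(b). Take $\delta=1$, $b=10$ and $n=\max(n_0,n_1)$. For the family in the proof of Theorem \ref{thm:main}(b), the set $\cG_0$ contains $\{g:\inf_{\Lambda_{2b}}g>a+1\}$. So Lemma \ref{lem:sparse} applies once $a$ is sufficiently negative, and \eqref{eq:nopath} then shows that $\ell_\star\ge a$.

Similarly, replace $\hl$ by a number $a$ in the family of Step I. Then $\cG_0$ contains $\{g:\sup_{\Lambda_{2b}}g\le a+1\}$, so Lemma \ref{lem:sparse} applies once $a$ is large. This was the only use of the definition of $\hl$. The proofs therefore go through with $u=\ell-a-5$, and we may take $\ell_0=a+5$.
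\end{proof}

\begin{thebibliography}{DGRS}

\bibitem[ABS]{ABS} G. Alberti, G. Bouchitt\'e and P. Seppecher, Phase transition with the line-tension effect. \emph{Arch. Rational Mech. Anal.} \textbf{144} (1998), 1--46.

\bibitem[Bog]{Bog} V. I. Bogachev, \emph{Gaussian Measures}. Amer. Math. Soc., 1998.

\bibitem[Cerf]{Cerf} R. Cerf, \emph{The Wulff Crystal in Ising and Percolation Models}. Lecture Notes in Math. \textbf{1878}, Springer, 2006.

\bibitem[CMN]{CMN} A. Chiarini, S. Muirhead and M. Nitzschner, Minimal surfaces and disconnection in strongly correlated percolation models. arXiv:2612.04062 (2026).

\bibitem[DGRS]{DGRS} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo, Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} \textbf{172} (2023), 839--913.

\bibitem[Lan]{Lan} N. S. Landkof, \emph{Foundations of Modern Potential Theory}. Springer, 1972.

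\bibitem[Mui]{Mui} S. Muirhead, A sprinkled decoupling inequality for Gaussian processes and applications. \emph{Electron. J. Probab.} \textbf{28} (2023).

\bibitem[MRV]{MRV} S. Muirhead, A. Rivera and H. Vanneuville, The phase transition for planar Gaussian percolation models without FKG. \emph{Ann. Probab.} \textbf{51} (2023).

\bibitem[MS]{MS} S. Muirhead and F. Severo, Percolation of strongly correlated Gaussian fields, I: Decay of subcritical connection probabilities. \emph{Probab. Math. Phys.} \textbf{5} (2024).

\bibitem[Nit]{Nit} M. Nitzschner, Disconnection by level sets of the discrete Gaussian free field and entropic repulsion. \emph{Electron. J. Probab.} \textbf{23} (2018).

\bibitem[NS]{NS} M. Nitzschner and A.-S. Sznitman, Solidification of porous interfaces and disconnection. \emph{J. Eur. Math. Soc.} \textbf{22} (2020), 2629--2672.

\bibitem[Roy]{Roy} T. Royen, A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. \emph{Far East J. Theor. Stat.} \textbf{48} (2014), 139--145.

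\bibitem[Sap]{Sap} A. Sapozhnikov, Random walks on infinite percolation clusters in models with long-range correlations. \emph{Ann. Probab.} \textbf{45} (2017), 1842--1898.

\bibitem[Sev]{Sev} F. Severo, Sharp phase transition for Gaussian percolation in any dimension. \emph{Ann. H. Lebesgue} \textbf{5} (2022), 987--1008.

\bibitem[Szn]{Szn} A.-S. Sznitman, Disconnection and level-set percolation for the Gaussian free field. \emph{J. Math. Soc. Japan} \textbf{67} (2015), 1801--1843.

\end{thebibliography}

\end{document}
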